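# Monte Carlo dynamics of spherical p-spin glasses: exact equations and a (log t)^(−4/5) relaxation law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive closed equations for the Metropolis dynamics of every spherical mixed $p$-spin glass, at any temperature, and prove that they are exact in the thermodynamic limit. They describe a Langevin dynamics whose clock and temperature are fixed self-consistently. For the pure models with $p\ge3$ at zero temperature, we prove that the energy converges to the threshold value, with an excess of exact order $(\log t)^{-4/5}$. The number of accepted moves per spin grows as $(\log t)^{1/5}$. No aging ansatz or adiabatic approximation is used.

---

Most of what is known about the off-equilibrium behavior of spherical spin glasses concerns the Langevin equation. Its correlation and response functions obey closed equations [1,2], which were proved in [3]. For pure models the energy is predicted to approach a threshold above the ground state [2]. Sellke [4] confirmed this in the limit of low positive temperature, without a sharp rate. For gradient flow, numerical integration indicates a decay with exponent $2/3$ [5].

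Less is known about the Metropolis algorithm. Bonilla, Padilla, Parisi and Ritort [6] solved it for the two-spin spherical model by diagonalizing the couplings, and asked for an extension to models with broken replica symmetry. In [7] they obtained the two-time functions of the same model. They also reduced its zero-temperature relaxation, by an adiabatic approximation, to that of a harmonic oscillator, whose energy decays as $1/\log t$. Rigorous diffusion limits of the algorithm are known for product measures, in equilibrium [8] and out of it [9], and for perturbations of Gaussian measures [10]. Recent mean-field equations for single-spin updates [11] concern a different dynamics, on Ising spins.

In this letter we treat all spherical mixed $p$-spin models, where in general there is no matrix to diagonalize. We first close the dynamical equations and prove convergence to them. We then determine the long-time relaxation of the pure models at zero temperature. It is slower than that of the oscillator, and its exponent is the same for all $p\ge3$.

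***The model and the algorithm.*** We write $\langle x,y\rangle=x\cdot y/N$ and $\|x\|^2=\langle x,x\rangle$, and keep $|x|$ for the Euclidean norm. On the sphere $\|\sigma\|=1$, with uniform probability measure $\nu$, the energy is

$$H(\sigma)=-\sum_{p=2}^{P}c_pN^{-(p-1)/2}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad \xi(q)=\sum_{p=2}^P c_p^2q^p, \tag{1}$$

where the $J$'s are independent standard Gaussians and $\xi\neq0$. The force, its radial part and its tangential part are described by

$$F=-\nabla H,\qquad \lambda=\langle\sigma,F\rangle,\qquad f=F-\lambda\sigma,\qquad B=\|f\|^2. \tag{2}$$

The letters $c,K$ denote positive constants that may change from line to line. They do not depend on $N$ or, unless stated, on time. We write $x\asymp y$ for $cy\le x\le Ky$.

With probability tending to one, the couplings satisfy, for all $\|x\|\le2$,

$$|\nabla^kH|_{\rm op}\le KN^{1-k/2}\ \ (0\le k\le3),\qquad |{\rm tr}\nabla^2H|\le K\sqrt N,\qquad |\nabla\,{\rm tr}\nabla^2H|\le K. \tag{3}$$

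The first bound is standard [4, Sec. 1.2]. The others follow because each partial trace of the term of degree $p$ is $N^{-1/2}$ times a Hamiltonian of degree $p-2$. Averages over the dynamics include the disorder, conditioned on (3).

The initial configuration has law $\nu$ and is independent of $H$. Fix a step size $\delta>0$. An elementary move is the small random rotation of [6,7],

$$\sigma'=\frac{\sigma+\delta g/\sqrt N}{\|\sigma+\delta g/\sqrt N\|}, \tag{4}$$

with $g$ a standard Gaussian vector. It is accepted with probability $a(\Delta H)=\min(1,e^{-\beta\Delta H})$, where $\Delta H=H(\sigma')-H(\sigma)$ and $0<\beta\le\infty$. For $\beta=\infty$ it is accepted when $\Delta H\le0$. One unit of Monte Carlo time $t$ consists of $N$ proposals.

***The law of an elementary move.*** Let $\hat f=f/|f|$, or any unit tangent vector if $f=0$. Then $Z=g\cdot\hat f$ and $Y=g\cdot\sigma/\sqrt N$ are independent standard Gaussians. Taylor expansion and (3) give, in mean square and uniformly in $\sigma$,

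$$\sigma'-\sigma=\frac{\delta}{\sqrt N}\,g-\frac{\delta Y+\delta^2/2}{N}\,\sigma+O(N^{-3/2}), \tag{5}$$

$$\Delta H=\delta^2\lambda/2-\delta\sqrt B\,Z+O(N^{-1/2}). \tag{6}$$

Vector errors are measured in the norm $\|\cdot\|$. The Hessian term $\delta^2g\cdot\nabla^2H\,g/2N$ is part of the error in (6), since its mean and standard deviation are $O(N^{-1/2})$.

Let $\phi$ be the standard Gaussian density, $Q(z)=\int_z^\infty\phi$, and $z=\delta\lambda/(2\sqrt B)$. Evaluating $a$ on the leading part of (6), define the acceptance rate $A=\mathbb E\,a$ and the mobility $\Gamma=\delta B^{-1/2}\,\mathbb E[Za]$. The Gaussian integrals give

$$A=Q(z)+A_+,\qquad \Gamma=\beta\delta^2A_+,\qquad A_+=e^{\beta\delta^2(\beta B-\lambda)/2}\,Q(\beta\delta\sqrt B-z), \tag{7}$$

and at zero temperature

$$A=Q(z),\qquad \Gamma=\delta\phi(z)/\sqrt B. \tag{8}$$

These coefficient functions already occur in [6,7,9]. They are smooth and positive for $B>0$. We define the *effective temperature* $\Theta(\lambda,B)=\delta^2A/(2\Gamma)$.

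Suppose that $B$ is bounded away from zero. The error in (6) then changes the decision to accept only with probability $o(1)$. Bessel's inequality gives $|\mathbb E[\chi g]|^2\le\mathbb E\chi^2$ for any scalar random variable $\chi$. Applying it to the difference of the two decisions, we find that the mean displacement in one step is

$$N^{-1}\,\Gamma\,(f-\Theta\sigma)+o(1/N). \tag{9}$$

***The closed equations.*** We use the intrinsic time $s$, defined by $ds=\Gamma\,dt$. The unknowns are a symmetric correlation $C$ and a response $R$, with $C(u,u)=R(u,u)=1$. Put $\Sigma(s,u)=\xi''(C(s,u))R(s,u)$ and $\mu=\lambda+\Theta$. For $s\ge u\ge 0$,

$$\partial_sR(s,u)=-\mu(s)R(s,u)+\int_u^s\Sigma(s,w)R(w,u)\,dw, \tag{10}$$

$$\partial_sC(s,u)=-\mu(s)C(s,u)+\int_0^s\Sigma(s,w)C(w,u)\,dw+\int_0^u\xi'(C(s,w))R(u,w)\,dw. \tag{11}$$

These have the form of the Langevin equations [1,2]. The temperature, however, is now the unknown function $\Theta(s)=\Theta(\lambda(s),B(s))$, where

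$$\begin{aligned}\lambda(s)&=\int_0^s\big[\Sigma(s,u)C(s,u)+\xi'(C(s,u))R(s,u)\big]\,du,\\
B(s)&=\xi'(1)-\lambda(s)^2+\int_0^s\Sigma(s,u)\Big[\int_0^s\Sigma(s,w)C(w,u)\,dw+2\int_0^u\xi'(C(s,w))R(u,w)\,dw\Big]du.\end{aligned} \tag{12}$$

With $D=B-\Theta\lambda$, the energy per spin, the Monte Carlo time and the number of accepted moves per spin are

$$E(s)=-\int_0^sD,\qquad t(s)=\int_0^s\frac1\Gamma,\qquad \mathcal N(s)=\frac2{\delta^2}\int_0^s\Theta. \tag{13}$$

Our first result is the following.

*For every $\xi$, $\delta>0$ and $0<\beta\le\infty$, eqs. (10)–(12) have a unique solution with $B>0$ for all $s\ge0$, and $t(s)\to\infty$. Let $s(t)$ be the inverse function. As $N\to\infty$, the overlap $\langle\sigma(t),\sigma(t')\rangle$, the energy per spin and the number of accepted moves per spin converge to $C(s(t),s(t'))$, $E(s(t))$ and $\mathcal N(s(t))$. The convergence is in probability, uniformly on bounded time intervals.*

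At zero temperature, (13) gives $dE/dt=-\delta\sqrt B\,[\phi(z)-zQ(z)]$. For $p=2$, where $\lambda=-2E$, this is the energy equation of [6].

In integral form, (10)–(12) are a Volterra system that is locally Lipschitz while $B>0$, and $B(0)=\xi'(1)>0$. Picard iteration gives a unique local solution. It can be continued as long as $C$, $R$ and $1/B$ remain bounded.

The integral terms in (10) and (11) are nonnegative while $C$ and $R$ are. Hence $C,R>0$ and $\lambda\ge0$. Iterating (10) gives the expansion [12]

$$R(s,u)=e^{-\int_u^s\mu}\sum_{n\ge0}\sum_{\pi}\int_{u<w_1<\dots<w_{2n}<s}\ \prod_{\{i,j\}\in\pi}\xi''(C(w_i,w_j))\,dw, \tag{14}$$

where $\pi$ runs over the at most $4^n$ non-crossing pairings of $2n$ points.

We first prove convergence on any interval $[0,s_*]$ on which the solution exists. Global existence will then follow from an entropy estimate.

***Convergence to the closed equations.*** In this section constants may depend on $s_*$. Fix a small mesh $h$, and take the numbers $\mu_j=\mu(jh)$ and $\Theta_j=\Theta(jh)$ from the solution. Consider the iteration

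$$y_{j+1}=y_j+h\,[F(y_j)-\mu_jy_j]+\sqrt{2h\Theta_j}\,G_j, \tag{15}$$

where $y_0,G_0,G_1,\dots$ are independent standard Gaussian vectors, independent of $H$.

We use the linear case of the state evolution theorem for mixed tensors ([13, Prop. 3.1], and [14, Thm. 2] for independent random inputs). It says the following. Let each $y_j$ be a fixed linear combination of the inputs and of $\eta_0,\dots,\eta_{j-1}$, with coefficient $hR_{ji}$ for $\eta_i$, where

$$\eta_j=F(y_j)-h\sum_{i<j}\xi''(C_{ji})R_{ji}\,y_i. \tag{16}$$

Then all scalar products among these vectors converge in probability to the covariances of scalar Gaussian variables obeying the same linear relations. The scalar $y_j$ have covariance $C_{ji}$, which defines these numbers recursively. The scalar $\eta_j$ have covariance $\xi'(C_{ji})$ and are independent of the inputs.

Substituting (16) in (15) puts our iteration in this form. The resulting recursions for $R_{ji}$ and $C_{ji}$ are the Euler discretizations of (10) and (11). On the diagonal,

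$$C_{j+1,j+1}=C_{jj}+2h(\lambda_j-\mu_jC_{jj}+\Theta_j)+O(h^2),$$

where $\lambda_j$ is the Riemann sum for $\lambda$ in (12). This is consistent with $C(s,s)=1$. Squaring $F(y_j)$ in (16) gives the Riemann sum for $B+\lambda^2$. By the discrete Gronwall inequality, all these quantities are within $Kh$ of the solution of (10)–(12).

Now express the covariance of the scalar $y_j$ through the inputs and the $\eta_i$, and let $h\to0$. We find that $C$ is a positive semidefinite kernel, so that $C\le1$, and that

$$C=C_0+\mathcal R[\xi'(C)], \tag{17}$$

where

$$C_0(s,u)=R(s,0)R(u,0)+2\int_0^{\min(s,u)}\Theta(w)R(s,w)R(u,w)\,dw,$$

$$\mathcal R[M](s,u)=\int_0^s\!dw\int_0^u\!dw'\,R(s,w)R(u,w')M(w,w').$$

We next couple the Metropolis chain to (15), starting from $\sigma(0)=y_0/\|y_0\|$. Divide the proposals into blocks at the times $t(jh)$. Block $j$ has duration $\Delta t_j=h/\Gamma(jh)+O(h^2)$, and we call its initial configuration $\sigma^{(j)}$.

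By (5) and Bessel's inequality, one step changes the overlap with $\sigma^{(j)}$ by an amount of conditional mean $O(1/N)$ and variance $O(N^{-2})$. Thus, with probability $1-o(1)$, the chain stays within $K\sqrt h$ of $\sigma^{(j)}$ throughout the block.

Write the decision at step $k$ as $\chi_k=1\{U_k\le a(\Delta H)\}$, with $U_k$ uniform on $[0,1]$. Introduce the frozen decision and the modified proposal

$$\bar\chi_k=1\Big\{U_k\le a\big(\delta^2\lambda(\sigma^{(j)})/2-\delta B(\sigma^{(j)})^{1/2}Z_k\big)\Big\},\qquad \tilde g_k=g_k+(Z_k'-Z_k)\hat f(\sigma_k),$$

where $Z_k'$ is a new standard Gaussian. Given $H$ and the past, $\tilde g_k$, $Z_k$ and $U_k$ are independent and have fixed laws. Therefore

$$G_j=\Big(\sum_k\bar\chi_k\Big)^{-1/2}\sum_k\bar\chi_k\tilde g_k,$$

with sums over block $j$, is exactly standard Gaussian and is independent of $H$ and of the earlier blocks. If all $\bar\chi_k$ vanish we draw $G_j$ afresh. We use these vectors in (15).

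We stop the comparison at the first $j$ for which $\|\sigma^{(j)}-y_j\|$ exceeds a small fixed constant. We also stop if $\|y_j\|$, $\lambda(y_j)$ or $B(y_j)$ is farther than $Kh$ from $1$, $\lambda(jh)$ or $B(jh)$, which has probability $o(1)$. Before stopping, $B$ stays away from zero, so $\Gamma$, $\Theta$ and $\sqrt A$ are Lipschitz functions of the configuration.

It follows that $\mathbb P(\chi_k\ne\bar\chi_k)\le K\sqrt h+o(1)$. The difference between the true step and $\delta\bar\chi_k\tilde g_k/\sqrt N$ therefore has mean square at most $(K\sqrt h+o(1))/N$. Its conditional mean is (9). Summing over the block, and using the law of large numbers for $\sum\bar\chi_k$, we get

$$\sigma^{(j+1)}=\sigma^{(j)}+\Delta t_j\,\Gamma\,(f-\Theta\sigma^{(j)})+\delta\sqrt{A\,\Delta t_j}\;G_j+\zeta_j+e_j. \tag{18}$$

The coefficients are evaluated at $\sigma^{(j)}$, and $\zeta_j$ has conditional mean zero. The errors satisfy $\mathbb E\|\zeta_j\|^2\le Kh^{3/2}+o(1)$ and $\mathbb E\|e_j\|^2\le Kh^3+o(1)$.

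The drifts in (15) and (18) differ by at most $Kh(\|\sigma^{(j)}-y_j\|+h)$. The noise amplitudes differ by at most $K\sqrt h\,(\|\sigma^{(j)}-y_j\|+h)$. The mean square $\mathcal D_j$ of the stopped difference thus obeys

$$\mathcal D_{j+1}\le(1+Kh)\mathcal D_j+Kh^{3/2}+o(1).$$

Hence both $\mathcal D_j$ and the probability of stopping are at most $K\sqrt h+o(1)$. Letting $N\to\infty$ and then $h\to0$ proves convergence of the overlaps, of $\lambda$ and $B$, and of the number of accepted moves.

We also need the diffusion $X_s$ on the sphere with initial law $\nu$ and generator

$$\mathcal L_s=\Theta(s)\Delta_S+f\cdot\nabla_S,$$

where $\Theta(s)$ is the deterministic function above. Its drift is $f-(1-1/N)\Theta X$. Its martingale part $\mathcal M$ is the integral of $\sqrt{2\Theta}\,dW$ projected on the tangent space, and removing the projection changes it by $O(N^{-1/2})$.

The same comparison applies to $X$, with $G_j$ the normalized increments of $W$. Thus $\langle X_s,X_u\rangle$, $\lambda(X_s)$ and $B(X_s)$ converge to $C$, $\lambda$ and $B$. From the overlaps of $y_j$ with the inputs we also get

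$$\mathbb E\langle X_s,\mathcal M_s-\mathcal M_u\rangle\to2\int_u^s\Theta(w)R(s,w)\,dw. \tag{19}$$

This limit is uniform in $u$, because the left side is equicontinuous.

Finally, (3) gives $\Delta_SH=N\lambda+O(\sqrt N)$, so Itô's formula yields $H(X_s)/N\to E(s)$. The function $H/N$ is Lipschitz, and both processes are approximated by (15). The energy of the chain therefore has the same limit.

***Entropy and the fluctuation-dissipation relation.*** Let $\rho_s$ be the density of $X_s$ with respect to $\nu$, for given $H$. It is smooth and positive, and it obeys $\partial_s\rho=-{\rm div}(\rho v)$ with $v=f-\Theta\nabla_S\log\rho$. Define

$$S_N=-N^{-1}\mathbb E\log\rho_s(X_s),\qquad I_N=\mathbb E\|\nabla_S\log\rho_s(X_s)\|^2,\qquad \Pi_N=\mathbb E\|v_s(X_s)\|^2.$$

Integration by parts, with ${\rm div}f=-\Delta_SH$, gives

$$\dot S_N=\Theta I_N-\lambda+o(1),\qquad \Pi_N=D+\Theta\dot S_N+o(1). \tag{20}$$

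The Gibbs inequality states that $-\int\rho\log\rho\,d\nu\le\gamma\int\rho|f|^2d\nu+\log\int e^{-\gamma|f|^2}d\nu$. At a fixed point of the sphere, $f$ has $N-1$ independent Gaussian components of variance $\xi'(1)$. The last integral therefore has disorder average $(1+2\gamma\xi'(1))^{-(N-1)/2}$, and conditioning on (3) costs at most a factor 2. Jensen's inequality with $\gamma=1/B(s)$ gives, for large $N$,

$$S_N(s)\le\tfrac12\log B(s)+K. \tag{21}$$

Since $S_N(0)=0$, eqs. (20) and (21) imply $B(s)\ge c\exp(-2\int_0^s\lambda)$. Moreover $\lambda,B\le K$ by (3), and $R(s,u)\le e^{K(s-u)}$ by (14). Since $z\ge0$, eqs. (7) and (8) also give $\Theta\le K$. None of these constants depends on $s_*$, so the solution is global.

It remains to check that $t(s)\to\infty$. For finite $\beta$ this follows from $\Gamma\le\beta\delta^2$. For $\beta=\infty$, eq. (8) gives $1/\Gamma\ge c\max(\lambda,\sqrt B)$, and either $\int_0^\infty\lambda$ diverges or $B$ is bounded below. This completes the proof of the first result.

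The quantity $\Pi_N$ controls violations of the fluctuation-dissipation theorem. The idea is due to Cugliandolo, Dean and Kurchan [15], and we derive the form that we need. Fix $s$, and put

$$m_w(x)=\mathbb E[X_s\,|\,H,X_w=x],\qquad R_N(s,w)=N^{-1}\mathbb E\sum_i(\nabla_Sm_w^i\cdot\nabla_Sx^i)(X_w).$$

By the Itô isometry, the left side of (19) equals $2\int_u^s\Theta R_N$. Integration by parts gives $\mathbb E\langle m_w,\mathcal L_wx\rangle=\mathbb E\langle m_w,v_w\rangle-\Theta R_N$. Take the scalar product of $X_s-X_u=\int_u^s\mathcal L_wx\,dw+\mathcal M_s-\mathcal M_u$ with $X_s$. Since $v$ is tangent to the sphere, we obtain

$$1-\mathbb E\langle X_s,X_u\rangle=\int_u^s\Theta R_N\,dw+\int_u^s\mathbb E\langle X_s-X_w,v_w(X_w)\rangle\,dw.$$

Let $d$ be the maximum of $1-\mathbb E\langle X_s,X_w\rangle$ over $w\in[u,s]$, and apply this identity at the maximizing time. The last term is at most $\sqrt{2d}\int_u^s\sqrt{\Pi_N}\le d/2+(s-u)\int_u^s\Pi_N$. With (19) we conclude that

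$$1-C(s,u)\le2\int_u^s\Theta(w)R(s,w)\,dw+2(s-u)\liminf_{N\to\infty}\int_u^s\Pi_N. \tag{22}$$

***Relaxation at zero temperature.*** From now on $\beta=\infty$, and the model is pure with $p\ge3$. Rescaling $H$ does not change the chain, so we choose $\xi(q)=q^p/[p(p-1)]$. Then $\xi''(q)=q^{p-2}$, and the threshold energy of [2] is $E_{\rm th}=-2/p$. Our second result is the following.

*For every $p\ge3$ and $\delta>0$, and all sufficiently large $t$,*

$$E(s(t))-E_{\rm th}\asymp(\log t)^{-4/5},\qquad \mathcal N(s(t))\asymp(\log t)^{1/5}, \tag{23}$$

*with constants depending only on $p$ and $\delta$.*

Homogeneity of $H$ and (12) give

$$\lambda(s)=-pE(s)=p\int_0^s\xi'(C(s,u))R(s,u)\,du. \tag{24}$$

We measure the distance from the threshold by $\epsilon=2-\lambda=p(E-E_{\rm th})$. From (8),

$$\Theta=\frac B\lambda\,\frac{zQ(z)}{\phi(z)},\qquad D=B\Big(1-\frac{zQ(z)}{\phi(z)}\Big)>0,\qquad \Gamma=\frac{2z\phi(z)}\lambda.$$

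Thus $\epsilon$ is strictly decreasing. For $s\ge1$ it follows that $\lambda\asymp1$, $z\ge c$ and $z^{-2}\asymp B$. Since $1-zQ(z)/\phi(z)\asymp z^{-2}$ for $z\ge c$, we have

$$\Theta\asymp B,\qquad -\dot\epsilon=pD\asymp\Theta^2,\qquad c\,e^{c/\Theta}\le1/\Gamma\le Ke^{K/\Theta}\qquad(s\ge1). \tag{25}$$

We now show that (21) is sharp up to a constant. The Sobolev inequality on the unit $n$-sphere with normalized measure reads [16]

$$\|\varphi\|_{L^{2n/(n-2)}}^2\le\|\varphi\|_{L^2}^2+\frac4{n(n-2)}\|\nabla\varphi\|_{L^2}^2.$$

Apply it to $\sqrt\rho$ with $n=N-1$, rescale the sphere, and use Jensen's inequality. This gives $e^{-2S_N}\le1+2I_N$ for large $N$. By (20),

$$\frac{d}{ds}e^{2S_N}\ge\Theta-Ke^{2S_N},\qquad\text{so}\qquad e^{2S_N(s)}\ge c\int_{s-1}^s\Theta.$$

As in [17], Bochner's formula and (3) give $|\Delta_SB|\le K$, while $|f\cdot\nabla_SB|\le KB$. Hence $B(s)-B(u)\le K\int_u^s(B+\Theta)$. By (25) and Gronwall's inequality, $\Theta\ge c\,\Theta(s)$ on $[s-1,s]$ when $s\ge2$.

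Together with (21), this shows that $|S_N(s)-\frac12\log\Theta(s)|\le K$ for $s\ge2$ and large $N$. Dividing the second equation of (20) by $\Theta$ and integrating, we obtain

$$0\le\limsup_{N\to\infty}\int_u^s\frac{\Pi_N}\Theta\le K+\frac12\log\frac{\Theta(s)}{\Theta(u)}+K\int_u^s\Theta\qquad(2\le u\le s). \tag{26}$$

***Upper bound on the energy.*** We claim that the system cannot be very cold while it is far above the threshold:

$$\epsilon(s)\le K\,\Theta(s)^{4/5}\qquad(s\ge2). \tag{27}$$

The argument shows that a colder system would move so little that its response would exceed what (24) allows.

Since $\epsilon$ decreases, it is enough to prove (27) at a time $s_1$ for which $\theta=\Theta(s_1)$ is the minimum of $\Theta$ on $[2,s_1]$. Write $\epsilon_1=\epsilon(s_1)\le2$. We may assume that $\theta$ is small and that $\epsilon_1\ge\theta^{4/5}$.

Let $\ell=c_0/\theta$ and $V=[s_1-2\ell,s_1]$, with $c_0$ small. By (26), $\Theta(u)\le K\theta\exp(K\int_u^{s_1}\Theta)$. A continuity argument backwards from $s_1$ gives $\theta\le\Theta\le K\theta$ on $V\cap[2,\infty)$. Since $\Theta(2)$ is a fixed positive number, this forces $V\subset(2,\infty)$ for small $\theta$.

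A second use of (26) gives $\limsup\int_V\Pi_N\le K\theta$. Along a subsequence, $\Pi_N\,ds$ therefore converges weakly on $V$ to a measure $\Pi$ of mass at most $K\theta$. So far the constants do not depend on $c_0$.

Take $u\le s$ in $V$. If $C(s,\cdot)\ge1/2$ on $[u,s]$, then (24) gives $\int_u^sR(s,w)\,dw\le K$. In that case (22) gives $1-C(s,u)\le K\theta+Kc_0$, which is below $1/4$ once $c_0$ is fixed small enough. By continuity in $u$, for all $u\le s$ in $V$,

$$C(s,u)\ge\frac12,\qquad\int_u^sR(s,w)\,dw\le K,\qquad1-C(s,u)\le K\theta+2(s-u)\,\Pi([u,s]). \tag{28}$$

Let a bar denote the average over $s\in[s_1-\ell,s_1]$. By (28) and Fubini's theorem, for $0\le\tau'\le\tau\le\ell$,

$$\overline{-\log\xi''(C(s-\tau',s-\tau))}\le K\theta+b(\tau-\tau')^2,\qquad b=K\theta^2.$$

Also $\mu\le\mu_*=2-\epsilon_1+K\theta$ on $V$. Apply Jensen's inequality to every term of (14). We find $\overline{R(s,s-\tau)}\ge r(\tau)$ for $\tau\le\ell$, where $r$ is the series (14) with $\mu$ replaced by $\mu_*$ and $\xi''(C)$ replaced by the stationary kernel $k(\tau)=e^{-K\theta-b\tau^2}$. Thus

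$$r'=-\mu_*r+(kr)*r,\qquad r(0)=1,\qquad\int_0^\ell r\le K. \tag{29}$$

In particular $r(\tau)\ge e^{-\mu_*\tau}$, and integrating the equation gives $r(\ell)\le K$.

For $\epsilon_1/4\le\omega\le\epsilon_1/2$, introduce the truncated Laplace transforms

$$L(\omega)=\int_0^\ell re^{-\omega\tau}d\tau,\qquad\tilde L(\omega)=\int_0^\ell kre^{-\omega\tau}d\tau.$$

They satisfy $c\le L\le K$ and $\tilde L\ge(1-K\theta)L-bL''$. Transforming (29) gives

$$(\omega+\mu_*)L\ge1+L\tilde L-Ke^{-\omega\ell}.$$

The last term covers the boundary value at $\ell$ and the part of the convolution beyond $\ell$. It is at most $K\theta$, because $\omega\ell\ge c\,\theta^{-1/5}$. Dividing by $L$, we obtain for small $\theta$

$$bL''\ge\frac{\epsilon_1}2-K\theta+\frac{(L-1)^2}L\ge\frac{\epsilon_1}4+c(L-1)^2. \tag{30}$$

We finish with the test-function method [18]. Multiply (30) by $\psi=(\omega-\epsilon_1/4)^4(\epsilon_1/2-\omega)^4$ and integrate by parts twice:

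$$\frac{\epsilon_1}4\int\psi\le\int\big[b\psi''(L-1)-c\psi(L-1)^2\big]\le Kb^2\int\frac{(\psi'')^2}\psi\le Kb^2\epsilon_1^{-4}\int\psi.$$

Hence $\epsilon_1^5\le K\theta^4$, which is (27). Combined with (25), it gives $\dot\epsilon\le-c\,\epsilon^{5/2}$ for $s\ge2$, as long as $\epsilon>0$. Therefore

$$\epsilon(s)\le Ks^{-2/3}. \tag{31}$$

***Lower bound on the energy.*** We split the correlation into generations, according to how many times the random force has acted. We show that only $O(s^{2/3})$ generations matter at time $s$, and that so few generations cannot come closer to the threshold than order $s^{-2/3}$.

Set $C_{-1}=0$ and $C_{n+1}=C_0+\mathcal R[\xi'(C_n)]$. By (17), the Schur product theorem and induction, the kernels

$$C_n-C_{n-1},\qquad C-C_n,\qquad M_n=\xi'(C_n)-\xi'(C_{n-1})$$

are positive semidefinite and pointwise nonnegative.

Put $d_n(s)=[1-C_n(s,s)]^{1/2}$. Since $\xi''\le1$ on $[0,1]$, the kernel $\xi'(C)-\xi'(C_n)$ at $(w,w')$ is at most $(C-C_n)(w,w')\le d_n(w)d_n(w')$. Consequently

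$$d_{n+1}(s)\le\int_0^sR(s,w)\,d_n(w)\,dw,\qquad d_{-1}=1. \tag{32}$$

Because $\mu\ge2-\epsilon$, eq. (14) gives $R(s,u)\le e^{\int_u^s\epsilon}\,r_0(s-u)$, where $r_0'=-2r_0+r_0*r_0$ and $r_0(0)=1$. For $\alpha>0$, the Laplace transform of $r_0$ at $2\cosh\alpha-2$ equals $e^{-\alpha}$. Iterating (32) and using (31), we get

$$d_n(s)\le\exp\big[Ks^{1/3}+(2\cosh\alpha-2)s-(n+1)\alpha\big].$$

Fix $s\ge1$ and take $\alpha=s^{-1/3}$. The numbers $q_n=C_n(s,s)$ increase from $q_{-1}=0$ to $1$, and

$$q_{n_*}\ge\tfrac12\quad\text{for some }n_*\le Ks^{2/3}. \tag{33}$$

Since $d_n\to0$ at every time, $\xi'(C)=\sum_{n\ge0}M_n$. Insert this in (24). The Cauchy–Schwarz inequality for the kernel $M_n$, together with $\mathcal R[M_n]=C_{n+1}-C_n$, gives

$$-E(s)\le\sum_{n\ge0}\sqrt{[\xi'(q_n)-\xi'(q_{n-1})]\,(q_{n+1}-q_n)}. \tag{34}$$

Sums of this kind give the value $\int_0^1\sqrt{\xi''}$ reached by the incremental optimization algorithms of [13,19]. Here we need the amount by which (34) falls short of that integral.

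Let $\kappa(q)=\sqrt{\xi''(q)}=q^{(p-2)/2}$, so that $\int_0^1\kappa=2/p$. The first factor under the root in (34) is at most $\kappa(q_n)\int_{q_{n-1}}^{q_n}\kappa$. The $n$th term is therefore at most

$$\frac12\int_{q_{n-1}}^{q_n}\kappa+\frac12\kappa(q_n)(q_{n+1}-q_n).$$

Summing, and using $\kappa(0)=0$, we obtain

$$E(s)-E_{\rm th}\ge\frac12\sum_{n\ge-1}\int_{q_n}^{q_{n+1}}[\kappa(q)-\kappa(q_n)]\,dq. \tag{35}$$

For $p\ge3$ we have $\kappa'\ge c$ on $[1/4,1/2]$. By (33), the points $q_n$ cut this interval into at most $n_*+1$ pieces. Each piece contributes to (35) at least a constant times its squared length, so the total is at least $c/(n_*+1)$. With (31), this proves

$$\epsilon(s)\asymp s^{-2/3}\qquad(s\ge1). \tag{36}$$

***Return to Monte Carlo time.*** Let $s$ be large. Equations (27) and (36) give $\Theta(s)\ge cs^{-5/6}$. By (25), it follows that $t(s)\le Ks\exp(Ks^{5/6})$.

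In the other direction, (25) and (36) give

$$\int_{s/2}^s\Theta^2\le K\epsilon(s/2)\le Ks^{-2/3}. \tag{37}$$

Thus $\Theta\le Ks^{-5/6}$ on at least half of $[s/2,s]$, and so $t(s)\ge cs\exp(cs^{5/6})$. The two bounds yield

$$s(t)\asymp(\log t)^{6/5}. \tag{38}$$

The lower bound on $\Theta$ gives $\int_0^s\Theta\ge cs^{1/6}$. The Cauchy–Schwarz inequality and (37), applied on dyadic intervals, give the matching upper bound. Hence $\mathcal N(s)\asymp s^{1/6}$. Substituting (38) here and in (36) proves (23).

In summary, the Metropolis dynamics of a spherical mixed $p$-spin glass is governed by the closed system (10)–(13), whether or not its equilibrium breaks replica symmetry. For pure models at zero temperature, the excess energy decays as $s^{-2/3}$ in intrinsic time. Rejected moves stretch the clock according to $\log t\asymp s^{5/6}$, and these two exponents combine to give $4/5$. The limit $N\to\infty$ is taken before $t\to\infty$ throughout. We have not determined the prefactors in (23), nor the long-time behavior of mixed models or at positive temperature.

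**References**

[1] A. Crisanti, H. Horner and H.-J. Sommers, Z. Phys. B **92**, 257 (1993).

[2] L. F. Cugliandolo and J. Kurchan, Phys. Rev. Lett. **71**, 173 (1993).

[3] G. Ben Arous, A. Dembo and A. Guionnet, Probab. Theory Relat. Fields **136**, 619 (2006).

[4] M. Sellke, *The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses*, arXiv:2305.07956.

[5] G. Folena, S. Franz and F. Ricci-Tersenghi, Phys. Rev. X **10**, 031045 (2020).

[6] L. L. Bonilla, F. G. Padilla, G. Parisi and F. Ritort, *Analytical solution of the Monte Carlo dynamics of a simple spin-glass model*, arXiv:cond-mat/9508004.

[7] L. L. Bonilla, F. G. Padilla, G. Parisi and F. Ritort, *Closure of the Monte Carlo dynamical equations in the spherical Sherrington-Kirkpatrick model*, arXiv:cond-mat/9602147.

[8] G. O. Roberts, A. Gelman and W. R. Gilks, Ann. Appl. Probab. **7**, 110 (1997).

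[9] B. Jourdain, T. Lelièvre and B. Miasojedow, Ann. Appl. Probab. **25**, 2263 (2015).

[10] J. Kuntz, M. Ottobre and A. M. Stuart, *Diffusion limit for the random walk Metropolis algorithm out of stationarity*, arXiv:1405.4896.

[11] Y. Dandi, D. Gamarnik, F. Pernice and L. Zdeborová, *Sequential dynamics in Ising spin glasses*, preprint (2025); Y. Kabashima, arXiv:2610.24942; G. Szamel, arXiv:2611.04078.

[12] A. Guionnet and C. Mazza, Probab. Theory Relat. Fields **131**, 493 (2005).

[13] A. El Alaoui, A. Montanari and M. Sellke, *Optimization of mean-field spin glasses*, arXiv:2001.00904.

[14] B. Huang and M. Sellke, *Optimization algorithms for multi-species spherical spin glasses*, arXiv:2308.09672.

[15] L. F. Cugliandolo, D. S. Dean and J. Kurchan, Phys. Rev. Lett. **79**, 2168 (1997).

[16] D. Bakry, I. Gentil and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators* (Springer, 2014), Ch. 6.

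[17] G. Ben Arous, R. Gheissari and A. Jagannath, Commun. Math. Phys. **373**, 1011 (2020).

[18] E. Mitidieri and S. I. Pohozaev, Proc. Steklov Inst. Math. **234**, 1 (2001).

[19] E. Subag, Commun. Pure Appl. Math. **74**, 1021 (2021).
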